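\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\TV}{\mathrm{TV}}
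\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}

\title[The Confinement Threshold for Fractional SDE]{The Confinement Threshold for Fractional SDE with Singular Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how strong a restoring force must be for the equation
\begin{equation}\tag{SDE}
\dd X_t=g(X_t)\dd t+u(X_t)\dd t+\dd W^H_t,\qquad X_0\in\R^d,
\end{equation}
to have an invariant measure. Here $W^H$ is a fractional Brownian motion with $H\in(0,1)$, the drift $u$ is Lipschitz with $u(x)\sim-\kappa|x|^{\beta-1}x$ at infinity and, for $H<1/2$, $g$ is a compactly supported distribution of any size in the Catellier--Gubinelli class. The threshold is $\beta=1-1/H$ in every dimension. Above it there is a unique stationary solution, it attracts every solution in total variation, and we identify the order of its tails. Below it there is no stationary solution. This proves the criterion predicted by Guggenberger--Chechkin--Metzler. At the threshold there is a phase transition in $\kappa$. In dimension one we locate it exactly, as the point where a persistence exponent equals one, and we compute the power law tail of the invariant measure. The main step is a multiscale argument which keeps a stationary solution near the origin while the noise is conditioned on a rare event involving all scales of its past.\\[1ex]
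\textbf{MSC2020 Subject Classification:} 60H10, 60G22, 37A25, 60H50, 60G15.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Sampling algorithms, averaging principles and estimators built from one long trajectory all presuppose that the underlying system has an equilibrium. We ask when this is so for
\begin{equation}\label{eq:sde}
X_t=X_0+\int_0^t g(X_r)\dd r+\int_0^t u(X_r)\dd r+W^H_t,\qquad t\geq0,
\end{equation}
where $g$ is singular and $u$ is a regular restoring force. For Brownian noise the answer is classical: a force of size $\kappa/|x|$ is critical, and whether it confines depends on $\kappa$, see \cite{Kha12,Ver97}. The proofs use the generator and the strong Markov property. Neither is available for a fractional Brownian motion (fBm) with $H\neq1/2$.

The ergodic theory of fractional SDE goes back to Hairer \cite{Hai05} and Hairer--Ohashi \cite{HO07}, who made the solution Markov by adjoining the past of the noise. Rates of convergence were studied in \cite{Hai05,DPT19,PR20,LS22}. In a separate development, \cite{CG16,GG25} showed that fBm makes the equation well posed for drifts in $B^\alpha_{\infty,\infty}$ with $\alpha>1-\frac1{2H}$. M\c{a}dry--Mayorcas \cite{MM25} joined the two theories and proved unique ergodicity for every such $g$ when $H<1/2$ and $u$ is uniformly dissipative. Dareiotis--Haress--L\^e \cite{DHL25} obtained exponential contraction for small $g$. All of these ergodic results assume that the restoring force grows at least linearly. They leave open how much confinement is really needed.

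Scaling suggests an answer. Put
\[
\beta_c\,:=\,1-\frac1H<0.
\]
If $g=0$ and $u(x)=-\kappa|x|^{\beta-1}x$, then $\rho^{-1}X_{\rho^{1/H}t}$ solves the same equation with $\kappa\rho^{\beta-\beta_c}$ in place of $\kappa$. So at large scales
\[
\begin{cases}
\beta>\beta_c,&\text{the drift dominates},\\
\beta=\beta_c,&\text{drift and noise are balanced},\\
\beta<\beta_c,&\text{the noise dominates}.
\end{cases}
\]
On the basis of simulations, Guggenberger--Chechkin--Metzler \cite{GCM22} predicted that a potential $|x|^c$ on the line has a stationary state when $c>2-1/H$ and has none below this value. This is the same condition, with $c=\beta+1$. Meerson--Sasorov \cite{MS24} derived it, together with the tail of the stationary law, by the optimal fluctuation method. For $\beta=0$ that tail is the Weibull tail of fractional storage processes \cite{Nor94}. We know of no proof of the criterion. Scaling does not even rule out confinement by a compactly supported drift: such a drift rescales to $\rho^{1/H-1}g(\rho\,\cdot)$, whose $L^1$ norm diverges when $H<1/(d+1)$.

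We work under the following standing assumption.

\begin{ass}\label{ass:main}
Let $d\geq1$, $H\in(0,1)$ and let $u:\R^d\to\R^d$ be Lipschitz. If $H<1/2$ then $g\in B^\alpha_{\infty,\infty}(\R^d;\R^d)$ for some $\alpha\in(1-\frac1{2H},0)$. If $H\geq1/2$ then $g=0$.
\end{ass}

Solutions are defined in Section~\ref{sec:solutions}. As in \cite{Hai05}, the initial condition may depend on the past of the noise. We call \eqref{eq:sde} \emph{ergodic} if it has a stationary solution $\bar X$ and every solution $X$ satisfies
\[
\lim_{t\to\infty}\big\|\mathcal L\big((X_{t+s})_{s\geq0}\big)-\mathcal L(\bar X)\big\|_{\TV}=0.
\]
The stationary solution is then unique in law, and we write $\pi$ for the law of $\bar X_0$. We call \eqref{eq:sde} \emph{null} if for every solution and every $M>0$
\[
\lim_{T\to\infty}\frac1T\int_0^T\PP(|X_t|\leq M)\dd t=0.
\]
A null equation has no stationary solution.

The critical case is governed by the scale invariant equation on the half-line
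\begin{equation}\label{eq:bessel}
\dd Y_t=-\kappa Y_t^{\beta_c}\dd t+\dd W^H_t,\qquad Y_0=1.
\end{equation}
Let $p_\kappa(T)$ be the probability that $Y$ stays positive on $[0,T]$. We show in Theorem~\ref{th:exponent} that $p_\kappa(T)=T^{-\theta(\kappa)+o(1)}$, and that there is exactly one $\kappa_c=\kappa_c(H)\in(0,\infty)$ with $\theta(\kappa_c)=1$. Our main result follows, with references to the more general statements from which it is assembled.

\begin{thm}\label{th:main}
Let Assumption~\ref{ass:main} hold, let $g$ have compact support and suppose that, for some $\kappa>0$ and $\beta<1$,
\[
u(x)=-\kappa|x|^{\beta-1}x+o(|x|^\beta)\qquad\text{as }|x|\to\infty.
\]
\begin{enumerate}
\item If $\beta>\beta_c$ then \eqref{eq:sde} is ergodic. With $q=2H(\beta-\beta_c)$ there are $c,C>0$ such that, for large $y$,
\[
e^{-Cy^q}\leq\pi(|x|>y)\leq e^{-cy^q}
\]
(Theorem~\ref{th:tight} and Proposition~\ref{prop:lower}).
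\item If $\beta<\beta_c$ then \eqref{eq:sde} is null. The same is true when $u=0$ (Theorem~\ref{th:escape}).
\item If $\beta=\beta_c$ there is $\kappa^*(H,d)\in[\kappa_c,\infty)$ such that \eqref{eq:sde} is null for $\kappa<\kappa_c$ and ergodic for $\kappa>\kappa^*$. In the ergodic case $\pi(|x|>y)$ lies between two negative powers of $y$ (Theorems~\ref{th:tight} and~\ref{th:escape}).
\item If $\beta=\beta_c$ and $d=1$ then one may take $\kappa^*=\kappa_c$, and for $\kappa>\kappa_c$
\[
\pi(|x|>y)=y^{-(\theta(\kappa)-1)/H+o(1)}.
\]
\end{enumerate}
\end{thm}

\begin{rem}
The thresholds and exponents do not depend on $g$. For $H<1/2$ we have $\beta_c<-1$, so a potential well of finite depth can confine the process, although no compactly supported drift can. For $H>1/2$ some potentials which grow like a power of $|x|$ fail to confine it. For $H=1/2$ one has $\theta(\kappa)=\frac12+\kappa$, and (4) agrees with the Gibbs density, which is of order $|x|^{-2\kappa}$ for the pure power drift.
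\end{rem}

\begin{rem}
Two parts of the critical case remain open: the single value $\kappa=\kappa_c$ in dimension one, and the interval $[\kappa_c,\kappa^*]$ in higher dimension. We do not obtain rates of convergence.
\end{rem}

\subsection{Main Challenges, Ideas and Organization}

In Section~\ref{sec:unique} we show that under Assumption~\ref{ass:main} alone the equation is either ergodic or null. No dissipativity is used. We join two solutions by a Girsanov shift, as in \cite{Hai05,HO07}, and conclude by a zero--two law argument in the spirit of \cite{Der76,TvH14}. This reduces the problem to the study of excursions away from a ball.

Suppose that excursions of length at least $T$ start at rate $T^{-\theta}$. They then occupy a fraction $T^{1-\theta}$ of the time, so one expects an equilibrium exactly when $\theta>1$. The upper bound on this rate is a union bound, which only uses stationarity of the increments of $W^H$. This gives the existence results of Section~\ref{sec:tight}. In higher dimension the critical case also needs a recursion over scales, of the kind used in fractal percolation \cite{CCD88}.

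The lower bound is the real difficulty. By Molchan's theorem \cite{Mol99}, fBm stays above $-1$ until time $T$ with probability $T^{H-1+o(1)}$, which is not summable. But this probability is an average over the past of the noise. With the past switched off one sees the Riemann--Liouville process, whose persistence exponent tends to infinity as $H\to0$ \cite{AK22}. So we have to make use of pasts that are atypical at every scale between $1$ and $T$. These pasts have also been driving $X$, and stationarity says nothing about where $X_0$ lies on such a rare event. It could lie far out on the wrong side of the well.

We resolve this in two steps. In Section~\ref{sec:exponent} we show that, at no cost in the exponent, persistence is implied by an intersection of \emph{independent} events, one for each annulus $K^j\leq|v|<K^{j+1}$ of the underlying white noise. The tools are positive association \cite{Pit82} and Cameron--Martin shifts, whose use for persistence problems we take from \cite{AD13}. In Section~\ref{sec:escape} we assume that an equilibrium exists and impose these events one at a time, from the largest scale to the smallest. Each has a fixed positive probability, while the time available at scale $j$ is long. Convergence to equilibrium therefore returns $X$ to a fixed ball before the next event is imposed. Thus an equilibrium forces long excursions to start at the full rate $T^{-\theta}$, and this is impossible if $\theta<1$.

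Section~\ref{sec:prelim} collects the facts about the noise and the equation that we need. The estimates for the singular drift are derived in Appendix~\ref{app:stability}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We write $W=W^H$, $b=g+u$, and $x^1=\langle x,e_1\rangle$ for the first coordinate. The oscillation and Lipschitz constant of a path on an interval $I$ are $\osc_I$ and $\Lip_I$. For $\gamma\in(0,2)$, $\cC^\gamma$ is the usual H\"older space on $[0,1]$. We set $\|\mu-\mu'\|_{\TV}=\sup_A|\mu(A)-\mu'(A)|$, and $\Ent$ denotes relative entropy. A random variable $\zeta$ has \emph{Gaussian tails} if $\E e^{c\zeta^2}<\infty$ for some $c>0$. This holds for suprema of continuous Gaussian processes on compact sets, and for sums of identically distributed variables with Gaussian tails against summable weights. Unnumbered constants $c,C>0$ may change from line to line.

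\subsection{Construction and Properties of the Noise}
Let $B$ be a two sided Brownian motion in $\R^d$ on a filtered space $(\Omega,\cF,(\cF_t)_{t\in\R},\PP)$. Thus $B_t-B_s$ is $\cF_t$-measurable and independent of $\cF_s$ for $s<t$. For $A\subset\R$ let $\cB(A)$ be generated by the increments of $B$ on $A$, and put
\[
W^A_t=c_H\int_A\Big((t-v)_+^{H-1/2}-(-v)_+^{H-1/2}\Big)\dd B_v .
\]
With the usual normalization of $c_H$, the fBm is $W=W^\R$. For $s\in\R$ and $t\geq0$ we split its increments into a \emph{memory} and an \emph{innovation},
\[
W_{s+t}-W_s=m^s_t+\tilde W^s_t,\qquad \tilde W^s_t=c_H\int_s^{s+t}(s+t-v)^{H-1/2}\dd B_v,
\]
and write $\tilde W=\tilde W^0$. The memory $m^s\in C(\R_+;\R^d)$ is $\cF_s$-measurable and lies in $\cC^\gamma$ for all $\gamma<H$. The process $s\mapsto m^s$ is stationary and ergodic. It is also Markov, because $m^{s+r}$ is $m^s_{r+\cdot}-m^s_r$ plus a function of the increments of $B$ on $[s,s+r]$.

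Shifting $B$ by $\int f$ shifts $\tilde W$ by
\[
(\sI f)_t=c_H\int_0^t(t-v)^{H-1/2}f(v)\dd v .
\]
Let $f\in L^2$ be deterministic, and let $\QQ$ be the Cameron--Martin measure under which $B-\int f$ is a Brownian motion. H\"older's inequality gives, for every event $A$ and $p>1$,
\begin{equation}\label{eq:CM}
\PP(A)\geq\QQ(A)^p\exp\Big(-\frac{p}{2(p-1)}\|f\|_{L^2}^2\Big).
\end{equation}

\begin{lem}\label{lem:CMnorm}
Let $\gamma>H+1/2$ and $h\in\cC^\gamma$ with $h_0=0$. Extend $h$ by $h_t=h_1$ for $t\geq1$. Then $h=\sI f$ with $\|f\|_{L^2(\R_+)}\leq C\|h\|_{\cC^\gamma}$, and $f|_{[0,t]}$ depends only on $h|_{[0,t]}$.
\end{lem}
\begin{proof}
Put $h=0$ on $\R_-$. For $H=1/2$ take $f=\dot h$. Otherwise Marchaud's formula \cite[Sec.~5]{SKM93} gives $f(t)$ as a constant multiple of
\[
\int_0^\infty\frac{h_t-h_{t-v}}{v^{H+3/2}}\dd v\quad(H<1/2),\qquad \int_0^\infty\frac{\dot h_t-\dot h_{t-v}}{v^{H+1/2}}\dd v\quad(H>1/2).
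\]
Up to the factor $C\|h\|_{\cC^\gamma}$, we have $|f(t)|\leq1+t^{1/2-H}+|t-1|^{1/2-H}$ on $[0,2]$ and $|f(t)|\leq t^{-H-1/2}$ on $[2,\infty)$. Both bounds are square integrable.
\end{proof}

Next we decompose the noise by scale. Let $\nu=H\wedge(1-H)$.

\begin{lem}\label{lem:blocks}
There are i.i.d.\ variables $(\zeta_i)_{i\in\mathbb Z}$ with Gaussian tails, $\zeta_i$ being measurable with respect to $\cB(\{2^i\leq|v|<2^{i+1}\})$, such that for $A=\pm[2^i,2^{i+1})$
\begin{align}
|W^A_t|&\leq\zeta_i\,|t|^H\min\{|t|/2^i,\,2^i/|t|\}^\nu&&\text{for all }t,\label{eq:block0}\\
|\partial_t^lW^A_t|&\leq\zeta_i\,2^{i/2}(2^i+|t|)^{H-1/2-l}&&\text{for }l=1,2\text{ and }\operatorname{dist}(t,A)\geq2^{i-1}.\label{eq:block1}
\end{align}
\end{lem}
\begin{proof}
By scaling take $i=0$. If $\operatorname{dist}(t,A)\geq1/2$ the kernel is smooth in $v\in A$. Integration by parts in $v$ gives \eqref{eq:block1} and $|W^A_t|\leq\zeta(1+|t|)^{(H-1/2)_+}$, with $\zeta=C\osc_AB$. Since $W^A_0=0$, this gives \eqref{eq:block0} for $|t|\leq1/2$ and for $|t|\geq3$. On $[-3,3]$ the increments of $W^A$ have smaller variance than those of $W$. So $W^A$ is a continuous Gaussian process there, and we add a multiple of its supremum to $\zeta$.
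\end{proof}

\begin{lem}\label{lem:count}
For $j\in\mathbb Z$ and $r=4^j$ let
\[
\xi_j=r^{-H}\osc_{[0,3r]}W+r^{1-H}\Lip_{[2r,3r]}W^{(-\infty,r)}.
\]
There are $c,C$, depending only on $H$ and $d$, such that for every set $J$ of $n$ integers and every $\sigma>0$
\[
\PP\big(\xi_j>\sigma\text{ for at least }n/2\text{ of the }j\in J\big)\leq(Ce^{-c\sigma^2})^n.
\]
\end{lem}
\begin{proof}
Lemma~\ref{lem:blocks} gives $\xi_j\leq C\sum_i2^{-\nu|i-2j|}\zeta_i$. By Cauchy--Schwarz, $\sum_{j\in J}\xi_j^2\leq C\sum_iw_i\zeta_i^2$ with deterministic $w_i\in[0,1]$ and $\sum_iw_i\leq Cn$. Independence and Jensen's inequality give $\E\exp(c\sum_J\xi_j^2)\leq C^n$. Now apply Markov's inequality.
\end{proof}

\subsection{Solution Concept for Singular SDE}\label{sec:solutions}
Let $g^n$ be mollifications of $g$ by kernels whose supports shrink to the origin. Lowering $\alpha$ slightly, we may assume that $g^n\to g$ in $B^\alpha_{\infty,\infty}$. For deterministic $\psi\in C(\R_+;\R^d)$ let $X^{\psi,n}$ be the classical solution of
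\begin{equation}\label{eq:psi}
X_t=\psi_t+\int_0^t(g^n+u)(X_r)\dd r+\tilde W_t.
\end{equation}
The following estimates are of the kind proved in \cite{GG25,DHL25,MM25}. We need them to be uniform in $\psi$, which is checked in Appendix~\ref{app:stability}.

\begin{prop}\label{prop:stability}
Let Assumption~\ref{ass:main} hold.
\begin{enumerate}
\item For each $T$, $X^{\psi,n}$ converges in $L^2(\Omega;C([0,T];\R^d))$, uniformly in $\psi$. The limit $X^\psi$ is a Lipschitz function of $\psi\in C([0,T];\R^d)$ with values in this space.
\item Let $H<1/2$ and $p\geq2$, and let $z$ be a deterministic continuous path. For $X=X^{\psi,n}$ and $0\leq t-s\leq1$,
\begin{align*}
\Big\|\int_s^tg^n(X_r+z_r)\dd r\Big\|_{L^p}&\leq C(t-s)^{1+\alpha H},\\
\Big\|\int_s^t\big(g^n(X_r+z_r)-g^n(X_r)\big)\dd r\Big\|_{L^p}&\leq C\|z\|_\infty(t-s)^{1+(\alpha-1)H},
\end{align*}
where $C$ does not depend on $n$, $\psi$, $z$ or $s$.
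\end{enumerate}
\end{prop}

Let $\bP_\psi$ be the law of $X^\psi$ and $\bP^t_\psi$ the law of $(X^\psi_{t+s})_{s\geq0}$. Integrals of $g$ along $X^\psi$ are understood as the corresponding limits. A \emph{solution} of \eqref{eq:sde} is the process $X^\psi$ with $\psi=X_0+m^0$, where $X_0$ is any $\cF_0$-measurable random variable on any filtered space as above. For $H<1/2$ these are the solutions constructed in \cite{DHL25,MM25}. A solution is \emph{stationary} if its law is invariant under time shifts.

The next four properties hold for $g^n$ and pass to the limit by Proposition~\ref{prop:stability}.
\begin{itemize}
\item[(S1)] Given $\cF_t$, the process $X_{t+\cdot}$ has law $\bP_{X_t+m^t}$, and $(X_t,m^t)$ is a Feller Markov process.
\item[(S2)] Under the measure $\QQ$ of \eqref{eq:CM}, $X^\psi$ is the solution built on $B-\int f$ with $\psi+\sI f$ in place of $\psi$. In particular $\bP_{\psi+\sI f}(A)^2\leq e^{\|f\|_{L^2}^2}\,\bP_\psi(A)$.
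\item[(S3)] On time intervals during which $X$ avoids $\supp g$, we have $\dd X=u(X)\dd t+\dd W$.
\item[(S4)] $\E\big|\int_0^Tg(X^\psi_r)\dd r\big|\leq C(1+T)$, with $C$ independent of $\psi$.
\end{itemize}
When $g$ has compact support, $R\geq1$ always denotes a radius with $\supp g\subset\{|x|<R\}$. We end this section with a comparison lemma.

\begin{lem}\label{lem:compare}
Let $\beta\leq0$, $\kappa,\rho\geq0$ and $\delta>0$. Let $x,w$ be continuous real paths on $[0,T]$ with $w_0=0$, such that $\dd x\geq-\kappa x^\beta\dd t+\dd w$ on intervals where $x>\rho$. Suppose that $\phi\geq0$ is measurable and
\[
x_0+w_t\geq\phi_t+\kappa\int_0^t\phi_s^\beta\dd s+\rho+\delta\qquad\text{for all }t\leq T.
\]
Then $x\geq\phi+\rho+\delta$ on $[0,T]$.
\end{lem}
\begin{proof}
Let $z_t=x_0+w_t-\kappa\int_0^t\phi^\beta$, so that $z\geq\phi+\rho+\delta$. Up to the first time at which $x=z-\delta/2$ we have $x>\phi+\rho$. Hence $x^\beta\leq\phi^\beta$ and $x\geq z$ up to that time. So there is no such time, and $x\geq z$ throughout.
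\end{proof}

\section{Uniqueness of the Invariant Measure}\label{sec:unique}

In this section $g$ need not have compact support.

\begin{thm}\label{th:alternative}
Under Assumption~\ref{ass:main}, equation \eqref{eq:sde} is either ergodic or null. If it is ergodic then, for every $M>0$,
\begin{equation}\label{eq:trap}
\limsup_{t\to\infty}\E\Big[\sup_{|x|\leq M}\bP_{x+m^0}(|X_t|>M)\Big]\leq\pi(|x|>M).
\end{equation}
\end{thm}

The proof uses one quantitative estimate.

\begin{lem}\label{lem:entropy}
There are $\gamma\in(0,H)$ and $\eps>0$ such that, whenever $|x|,|y|,\|m\|_{\cC^\gamma}\leq M$,
\[
\Ent\big(\bP^1_{x+m}\,\big|\,\bP^1_{y+m}\big)\leq C_M|x-y|^{2\eps}.
\]
\end{lem}
\begin{proof}
Relative entropy is jointly lower semicontinuous. So it suffices to treat $b=g^n+u$, with constants independent of $n$. Let $X=X^{x+m,n}$, $z=y-x$ and $X'_t=X_t+(1-t)_+z$. Then $X'=X$ on $[1,\infty)$, and $X'$ solves \eqref{eq:psi} with $\psi=y+m$ and with $\tilde W$ replaced by $\tilde W+h$, where
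\[
h_t=-(t\wedge1)z+\int_0^t\big(b(X_r)-b(X'_r)\big)\dd r .
\]
The process $h$ is adapted, and constant after time $1$. We claim that for some $\gamma'>H+1/2$
\begin{equation}\label{eq:hbound}
\E\|h\|^2_{\cC^{\gamma'}}\leq C_M|z|^{2\eps}.
\end{equation}
Let $H<1/2$. Interpolating the two bounds of Proposition~\ref{prop:stability}(2) gives
\[
\|h_t-h_s\|_{L^p}\leq C_M|z|^\eps(t-s)^{1+\alpha H-\eps H}\qquad\text{for every }p\geq2.
\]
Since $1+\alpha H>H+1/2$, Kolmogorov's criterion gives \eqref{eq:hbound} for small $\eps$. Let $H\geq1/2$. On $[0,1]$ we have $|\dot h|\leq C|z|$ and $\|\dot h\|_{\cC^\gamma}\leq C_M(1+\|X\|_{\cC^\gamma})$, while $\E\|X\|^2_{\cC^\gamma}\leq C_M$ by Gr\"onwall's lemma. Interpolation gives \eqref{eq:hbound} with $\gamma'=1+(1-\eps)\gamma$, which exceeds $H+1/2$ for $\gamma$ close to $H$ and $\eps$ small.

By Lemma~\ref{lem:CMnorm}, $h=\sI f$ with $f$ adapted and $\E\|f\|^2_{L^2}\leq C_M|z|^{2\eps}$. The law of $B+\int f$ has entropy at most $\frac12\E\|f\|^2_{L^2}$ relative to Wiener measure \cite{Leh13}. The map which sends $B$ to $X^{y+m,n}$ sends $B+\int f$ to $X'$, and entropy does not increase under measurable maps.
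\end{proof}

For $m\in\cC^\gamma$, the lemma shows that the measures $\bP^1_{x+m}$, $x\in\R^d$, are equivalent. By Pinsker's inequality they depend continuously on $x$ in total variation. By the Bretagnolle--Huber inequality $\|\cdot\|_{\TV}\leq1-\frac12e^{-\Ent}$, there is $c_M>0$ with
\begin{equation}\label{eq:overlap}
\|\bP^1_{x+m}-\bP^1_{y+m}\|_{\TV}\leq1-c_M\qquad\text{if }|x|,|y|,\|m\|_{\cC^\gamma}\leq M.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:alternative}]
\emph{Step 1: if the equation is not null, it has a stationary solution.} Take a solution for which the defining limit fails. Let $\mu_T$ be the average over $t\in[0,T]$ of the law of $(X_t,m^t)$. Its second marginal is always the law $\mathbf m$ of $m^0$. Compactify $\R^d$ by one point, take a weak limit along a suitable sequence $T\to\infty$, and restrict it to finite $x$. This gives a measure $\mu\neq0$ whose second marginal is at most $\mathbf m$.

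Let $P_t$ be the semigroup from (S1), and let $\varphi\geq0$ be bounded, continuous and zero for large $|x|$. Extended by zero at infinity, $P_t\varphi$ is lower semicontinuous. Hence
\[
\mu(\varphi)=\lim\mu_T(\varphi)=\lim\mu_T(P_t\varphi)\geq\mu(P_t\varphi).
\]
So $\mu\geq\mu P_t$, and the two measures coincide because they have the same mass. Normalize $\mu$. Its second marginal is invariant for the memory process and absolutely continuous with respect to the ergodic measure $\mathbf m$, so it equals $\mathbf m$. Choosing $X_0$ so that $(X_0,m^0)$ has law $\mu$ gives a stationary solution.

\emph{Step 2: if there is a stationary solution $\bar X$, the equation is ergodic.} Call a sequence $(a_n)$ \emph{recurrent} if the lower density of $\{n:|a_n|\leq M\}$ tends to $1$ as $M\to\infty$. By Birkhoff's theorem, $(\bar X_n)$ and $(\|m^n\|_{\cC^\gamma})$ are almost surely recurrent. Condition on $m^0=m$. For $\mathbf m$-almost every $m$, the sequence $(\|m^n\|_{\cC^\gamma})$ is still almost surely recurrent, and $(X_n)$ is $\bP_{x+m}$-almost surely recurrent for some $x$. By equivalence of the measures $\bP^1_{x+m}$, the latter then holds for all $x$.

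Fix such an $m$. Let $X=X^{x+m}$ and $X'=X^{y+m}$ be built on the same $B$. Let $A$ be a tail event on path space, so that for each $n$ we can write $\{X\in A\}=\{X_{n+1+\cdot}\in A_n\}$. By (S1) and L\'evy's zero--one law, almost surely
\[
\bP^1_{X_n+m^n}(A_n)\to\ind_A(X),\qquad\bP^1_{X'_n+m^n}(A_n)\to\ind_A(X').
\]
By recurrence there is almost surely an $M$ such that $|X_n|,|X_n'|,\|m^n\|_{\cC^\gamma}\leq M$ for infinitely many $n$. Then \eqref{eq:overlap} forces $\ind_A(X)=\ind_A(X')$. So $\bP_{x+m}$ and $\bP_{y+m}$ agree on the tail $\sigma$-field, and by reverse martingale convergence
\begin{equation}\label{eq:merge}
\|\bP^t_{x+m}-\bP^t_{y+m}\|_{\TV}\to0 .
\end{equation}
The maps $x\mapsto\bP^t_{x+m}$, $t\geq1$, are equicontinuous. Hence \eqref{eq:merge} is uniform for $x,y$ in bounded sets.

Given any solution $X$, couple $(X_0,m^0)$ with the initial data of $\bar X$ so that the memories agree. Dominated convergence in \eqref{eq:merge} gives convergence in total variation. Taking $y=\bar X_0$ and the supremum over $|x|\leq M$ gives \eqref{eq:trap}.
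\end{proof}

\section{The Critical Persistence Exponent}\label{sec:exponent}

The main result of this section concerns equation \eqref{eq:bessel}.

\begin{thm}\label{th:exponent}
For every $\kappa\geq0$ the limit
\[
\theta(\kappa)=\lim_{T\to\infty}\frac{-\log p_\kappa(T)}{\log T}
\]
exists and is finite. It is a continuous, nondecreasing and convex function of $\kappa^H$. Moreover $\theta(0)=1-H$ and $\theta(\kappa)\to\infty$ as $\kappa\to\infty$. Consequently there is $\kappa_c\in(0,\infty)$ such that $\theta(\kappa)-1$ has the sign of $\kappa-\kappa_c$.
\end{thm}

We prove it at the end of the section. Until then $\theta(\kappa)$ denotes the lower limit. The case $\kappa=0$ is Molchan's theorem \cite{Mol99}, which states that
\begin{equation}\label{eq:molchan}
\PP\Big(\inf_{[0,T]}W^1>-1\Big)=T^{H-1+o(1)} .
\end{equation}
The process $Y$ stays positive on $[0,T]$ if and only if there is a continuous $\phi>0$ with
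\begin{equation}\label{eq:sub}
\phi_t+\kappa\int_0^t\phi_s^{\beta_c}\dd s<1+W^1_t\qquad\text{for all }t\leq T.
\end{equation}
One direction is Lemma~\ref{lem:compare}. For the other, take for $\phi$ the solution started slightly below $1$. Since $H\beta_c+1=H$, the equation is scale invariant. So started from $y$ it stays positive with probability $p_\kappa(Ty^{-1/H})$.

\begin{lem}\label{lem:finite}
For every $\kappa$ we have $\theta(\kappa)<\infty$.
\end{lem}
\begin{proof}
Let $f(v)=N(1+v)^{-1/2}\ind_{[0,T]}(v)$. Then $\|f\|^2_{L^2}=N^2\log(1+T)$ and $(\sI f)_t\geq cN\min\{t^{H+1/2},t^H\}$ on $[0,T]$. Take $\phi_t=(1+t^H)/4$. The left side of \eqref{eq:sub} is at most $\frac14+Ct^H$, which is less than $\frac12+(\sI f)_t$ on $[0,T]$ for some $N$ independent of $T$. So \eqref{eq:sub} holds whenever $W^1-\sI f>-1/2$ on $[0,T]$. Now apply \eqref{eq:CM} and \eqref{eq:molchan}.
\end{proof}

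The next proposition is the factorization described in the introduction. For $K>1$ put
\[
\sA_j=\{K^j\leq|v|<K^{j+1}\},\qquad V^k=W^{\{|v|\geq K^k\}} .
\]

\begin{prop}\label{prop:factor}
Let $\kappa,\eps>0$. There are $K\geq2$, $\lambda,L>0$ and events $F_j\in\cB(\sA_j)$, $O_n\in\cB(\{|v|\geq K^n\})$ with
\[
\PP(F_j)=\fp\geq2K^{-\theta(\kappa)-\eps},\qquad\PP(O_n)\geq1/2,
\]
such that for $0\leq k\leq n$ the following holds on $F_{k,n}:=O_n\cap\bigcap_{k\leq j<n}F_j$.
\begin{itemize}
\item[(a)] $|V^k_t|\leq LK^{kH}$ for $|t|\leq K^k$, and $|\partial_t^lV^k_t|\leq LK^{k(H-l)}$ for $|t|\leq K^k/2$ and $l=1,2$.
\item[(b)] If $k<n$, there is a measurable $\phi$ with $\phi_t\geq\lambda t^H$ such that
\[
\phi_t+\kappa\int_0^t\phi_s^{\beta_c}\dd s+\lambda t^H\leq\langle V^k_t,e_1\rangle+LK^{kH}\qquad\text{for }0\leq t\leq K^{n-1}.
\]
\end{itemize}
\end{prop}
\begin{proof}
Write $\theta=\theta(\kappa)$. Let $\lambda,\eta\in(0,1/4)$, to be chosen below, and put $\Gamma=K^\eta$. We let $K\to\infty$ along powers of $2$ for which $p_\kappa(K)=K^{-\theta+o(1)}$. Such a sequence exists because $p_\kappa$ is monotone.

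\emph{Step 1: one annulus.} Let $Z$ be the first coordinate of $W^{\sA_0}$. Consider three events in $\cB(\sA_0)$.
\begin{itemize}
\item[$G_1$:] there is a continuous $\varphi>0$ on $[\Gamma,K/\Gamma]$ with $\varphi_t+\kappa\int_\Gamma^t\varphi^{\beta_c}<Z_t+\lambda t^H$ on this interval;
\item[$G_2$:] $Z_t>-C_0t^H$ for all $t\in[1/\Gamma,\Gamma]\cup[K/\Gamma,K\Gamma]$;
\item[$G_3$:] $\zeta_i\leq\log K$ whenever $1\leq2^i<K$.
\end{itemize}
By \eqref{eq:block0}, on $[\Gamma,K/\Gamma]$ the difference $|W^1_t-Z_t|$ is at most $\Gamma^{-\nu}t^H$ times a variable with Gaussian tails, uniformly in $K$. So $1+W^1_t\leq Z_t+\lambda t^H$ on this interval, outside an event whose probability is smaller than any power of $K$. By \eqref{eq:sub}, $\PP(G_1)\geq K^{-\theta-o(1)}$. The probability of $G_3^c$ is also smaller than any power of $K$.

By \eqref{eq:block0} we can choose $C_0$, independent of $K$, $\eta$ and $\lambda$, such that for every $r>0$ we have $Z_t>-C_0t^H$ on $[r,2r]$ with probability at least $1/2$. The event $G_2$ is an intersection of at most $C(1+\log\Gamma)$ events of this kind. These events and $G_1$ are open and increasing in $Z$. For each fixed $v$ the kernel of $W_t$ has one sign for all $t\geq0$, so $\E Z_sZ_t\geq0$ for $s,t\geq0$. Pitt's theorem \cite{Pit82} says that increasing events of a Gaussian vector with nonnegative covariances are positively correlated. It extends to open increasing sets of paths by piecewise linear approximation. Hence $G=G_1\cap G_2\cap G_3$ satisfies
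\[
\PP(G)\geq K^{-\theta-C\eta-o(1)},
\]
with $C$ independent of $\lambda$ and $\eta$.

\emph{Step 2: a shift.} Let $c_1>0$ be the constant with $c_H\int_{t/2}^t(t-v)^{H-1/2}\dd v=c_1t^{H+1/2}$. Put
\[
C_\lambda=\kappa\lambda^{\beta_c}/H,\qquad\mu=5\lambda/c_1,\qquad\mu'=(2C_0+C_\lambda+4\lambda)/c_1 ,
\]
and for $v>0$ let
\[
f(v)=v^{-1/2}\big(\mu+\mu'\ind_{\mathsf U}(v)\big),\qquad\mathsf U=\bigcup_{j\in\mathbb Z}\big[K^j/(2\Gamma),K^j\Gamma^2\big).
\]
Set $f=0$ on $\R_-$. Let $F_j$ be the event that the increments of $B-e_1\int f$ on $\sA_j$ belong to $G$, after Brownian rescaling to $\sA_0$. The form of $f$ makes $\fp=\PP(F_j)$ independent of $j$. By \eqref{eq:CM},
\[
\frac{-\log\fp}{\log K}\leq p(\theta+C\eta)+\frac p{p-1}\big(\mu^2+3\eta\mu'^2\big)+o(1).
\]
Choose $p$ close to $1$, then $\lambda$ small, then $\eta$ small. This gives $\fp\geq2K^{-\theta-\eps}$ for large $K$. Finally, let $O_n$ be the event that $\sum_{2^i\geq K^n}(K^n/2^i)^\nu\zeta_i$ is at most twice its mean.

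\emph{Step 3: verification.} Work on $F_{k,n}$ and let $h=\sI(f\ind_{[K^k,K^n)})$. This function vanishes on $(-\infty,K^k]$. So (a) follows by summing Lemma~\ref{lem:blocks} over the dyadic blocks of the noise $B-e_1\int f\ind_{[K^k,K^n)}$, using $G_3$ and $O_n$. In the same way, $|V^k_t|\leq CK^{kH}$ for $0\leq t\leq K^{k+1}$ when $k<n$, with $C$ depending on $K$.

For (b), write
\[
\langle V^k,e_1\rangle=\sum_{j=k}^{n-1}Z^j+\langle V^n,e_1\rangle+h,
\]
where $Z^j$ satisfies the rescaled conditions $G_1$ and $G_2$. Let $\varphi^j$ be the function given by $G_1$ on the \emph{core} $[K^j\Gamma,K^{j+1}/\Gamma]$. Define $\phi_t=\lambda t^H+\varphi^j_t$ on the cores with $k<j\leq n-2$, and $\phi_t=\lambda t^H$ elsewhere. Then
\begin{equation}\label{eq:accum}
\kappa\int_0^t\phi^{\beta_c}\leq C_\lambda t^H\qquad\text{for all }t\geq0.
\end{equation}
This gives (b) for $t\leq K^{k+1}$, if $L$ is large.

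Now let $K^{k+1}\leq t\leq K^{n-1}$. By \eqref{eq:block0}, $G_3$ and $O_n$, the total contribution of $V^n$ and of all the $Z^j$ with $t\notin(K^j/\Gamma,K^{j+1}\Gamma)$ is at most $C\Gamma^{-\nu}(\log K)\,t^H$ in absolute value. For large $K$ this is at most $\lambda t^H$. Restricting the integral which defines $h_t$ to $[t/2,t]$ gives
\[
h_t\geq5\lambda t^H,\qquad\text{and}\qquad h_t\geq(2C_0+C_\lambda+4\lambda)t^H\quad\text{if }t\in[K^j/\Gamma,K^j\Gamma^2)\text{ for some }j.
\]
If $t$ lies in a gap $(K^j/\Gamma,K^j\Gamma)$ between cores, then $G_2$ for $Z^{j-1}$ and $Z^j$ gives
\[
\langle V^k_t,e_1\rangle\geq h_t-(2C_0+\lambda)t^H\geq(C_\lambda+3\lambda)t^H,
\]
and (b) follows from \eqref{eq:accum}. If $t$ lies in the $j$-th core, then $G_1$ and $\phi\geq\varphi^j$ give
\[
\langle V^k_t,e_1\rangle\geq\phi_t+\kappa\int_{K^j\Gamma}^t\phi^{\beta_c}-3\lambda t^H+h_t .
\]
The missing term $\kappa\int_0^{K^j\Gamma}\phi^{\beta_c}$ is at most $C_\lambda t^H$ when $t<K^j\Gamma^2$. When $t\geq K^j\Gamma^2$ it is at most $C_\lambda\Gamma^{-H}t^H\leq\lambda t^H$, for large $K$. In both cases the lower bounds on $h_t$ give (b).
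\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exponent}]
Let $\kappa>0$ and apply Proposition~\ref{prop:factor}. By \eqref{eq:block0} there is a $C$ such that, with probability at least $1/2$, $|W^{(-1,1)}_t|\leq C+\lambda t^H$ for all $t\geq0$. This event is independent of $F_{0,n}$. On their intersection, (b) and Lemma~\ref{lem:compare} show that the solution of \eqref{eq:bessel} started from $y=L+C+1$ stays positive until time $K^{n-1}$. Hence $p_\kappa(K^{n-1}y^{-1/H})\geq\fp^n/4$ for all $n$. So the upper limit is at most $\theta(\kappa)+\eps$, and the limit exists.

Monotonicity is clear from \eqref{eq:sub}. The function $(\phi,\sigma)\mapsto\sigma^{1/H}\phi^{\beta_c}=\phi\,(\sigma/\phi)^{1/H}$ is jointly convex on $\{\phi>0,\sigma\geq0\}$. So the set of pairs $(W^1,\sigma)$ for which \eqref{eq:sub} can be solved with $\kappa=\sigma^{1/H}$ is convex. Gaussian measures are log-concave \cite{Bor74}, so $\log p_\kappa(T)$ is concave in $\kappa^H$, and $\theta$ is convex in $\kappa^H$. A finite, convex, nondecreasing function on $[0,\infty)$ is continuous.

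Finally, suppose that \eqref{eq:sub} holds, and let $S=1+\sup_{[0,r]}W^1$ for some $r\leq T$. Then $\phi\leq S$ on $[0,r]$, so $\kappa rS^{\beta_c}<S$, that is, $S>(\kappa r)^H$. Therefore $\xi_j>\kappa^H-1$ whenever $1\leq4^j\leq T$. Lemma~\ref{lem:count} gives $\theta(\kappa)\geq c\kappa^{2H}-C$. The last claim follows from convexity and $\theta(0)<1$.
\end{proof}

\section{A Priori Estimates and Tightness}\label{sec:tight}

In this section we assume the following, in addition to Assumption~\ref{ass:main}.

\begin{ass}\label{ass:confine}
The support of $g$ is contained in $\{|x|<R\}$, and for some $\beta<1$, $\kappa>0$ and $\Lambda\geq1$
\[
\langle u(x),x\rangle\leq-\kappa|x|^{1+\beta},\qquad|u(x)|\leq\Lambda\kappa|x|^\beta\qquad\text{for }|x|\geq R.
\]
\end{ass}

\begin{thm}\label{th:tight}
Let Assumptions~\ref{ass:main} and~\ref{ass:confine} hold.
\begin{enumerate}
\item If $\beta>\beta_c$ then \eqref{eq:sde} is ergodic and $\pi(|x|>y)\leq Ce^{-cy^q}$, where $q=2H(\beta-\beta_c)$.
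\item Let $\beta=\beta_c$. Put $\vartheta=\theta(\kappa)$ if $d=1$, and $\vartheta=c\kappa^{2H}-C$ if $d\geq2$, for suitable $c,C>0$ which depend only on $H$, $d$ and $\Lambda$. If $\vartheta>1$ then \eqref{eq:sde} is ergodic and $\pi(|x|>y)\leq y^{-(\vartheta-1)/H+o(1)}$.
\end{enumerate}
\end{thm}

We first prove a deterministic lemma. Let $a=1/(8\Lambda)$.

\begin{lem}\label{lem:calm}
There is $c_0=c_0(\beta)>0$ with the following property. Let $x,w$ be continuous on $[s,t]$, with $\dd x=u(x)\dd r+\dd w$ on intervals where $|x|\geq R$. If $\rho\geq8R$ and $\osc_{[s,t]}w\leq a\rho$, then for all $r\in[s,t]$
\[
|x_r|\leq|x_s|+\rho,\qquad\text{and}\qquad|x_r|\leq\rho\quad\text{if }c_0\kappa(r-s)\geq|x_s|^{1-\beta}.
\]
\end{lem}
\begin{proof}
Let $z=x-(w-w_s)$. When $|z|\geq\rho/2$ we have $\Lambda|x-z|\leq|z|/4$. Hence $\frac34|z|\leq|x|\leq\frac54|z|$, in particular $|x|>R$, and
\[
\frac{\dd}{\dd r}|z|=\frac{\langle u(x),z\rangle}{|z|}\leq-\kappa|x|^\beta\,\frac{|x|-\Lambda|x-z|}{|z|}\leq-\frac\kappa2|x|^\beta .
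\]
So $|z|^{1-\beta}$ decreases at rate at least $c_0\kappa$ as long as $|z|\geq\rho/2$. Both claims follow.
\end{proof}

In the critical case each scale is crossed with a probability that is bounded below, so we must bound the length of excursions. Put $R_*=64R$. Let $S(\rho,T)$ be the event that some solution of $\dd x=u(x)\dd t+\dd W$ on $[0,T]$ satisfies $|x_0|\leq\rho$ and $|x_t|\geq R_*$ for all $t\leq T$. This event and the similar ones below are closed in the driving path, by the Arzel\`a--Ascoli theorem.

\begin{lem}\label{lem:survive}
Let $\beta=\beta_c$ and $0<\vartheta'<\vartheta$, with $\vartheta$ as in Theorem~\ref{th:tight}. Then
\[
\PP\big(S(\rho,T)\big)\leq C\big(T\rho^{-1/H}\big)^{-\vartheta'}\qquad\text{for all }\rho\geq R_*,\ T\geq1 .
\]
\end{lem}
\begin{proof}
Let $d=1$. A solution which stays above $R_*$ satisfies $x_t+\kappa\int_0^tx^{\beta_c}<2\rho+W_t$. By \eqref{eq:sub}, scaling and symmetry, the probability is at most $2p_\kappa(T(2\rho)^{-1/H})$, and Theorem~\ref{th:exponent} applies.

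Let $d\geq2$. Put $\sigma=(c_0\kappa)^H$, so that in Lemma~\ref{lem:calm} the level $\sigma\tau^H$ is forgotten after time $\tau$. Put $\ell=\frac12\,32^{-H}a$. We may assume that $\sigma$ is larger than any given constant depending on $H$, $d$ and $\Lambda$, because otherwise we can arrange that $\vartheta\leq0$.

\emph{Step 1: survival at one scale is unlikely.} For $I=[s,s+r]$ let $I^-=[s-r,s+r]$. Let $D_I\in\cB(I^-)$ be the event that there are paths $x,h$ on $I$ with
\[
\dd x=u(x)\dd t+\dd W^{I^-}+\dd h,\qquad\Lip_Ih\leq\ell\sigma r^{H-1},\qquad|x_s|\leq\sigma(r/4)^H,\qquad\inf_I|x|\geq R_* .
\]
Its probability $\mathsf a(r)$ does not depend on $s$, and vanishes if $\sigma(r/4)^H<R_*$. Suppose that $\sigma(r/4)^H\geq R_*$, and let
\[
J_1=[s+r/2,\,s+5r/8],\qquad J_2=[s+7r/8,\,s+r].
\]
The intervals $J_1^-$ and $J_2^-$ are disjoint subsets of $I^-$. By scaling, outside an event of probability $\delta\leq Ce^{-c\sigma^2}$ we have
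\[
\osc_IW^{I^-}\leq\ell\sigma r^H,\qquad\Lip_{J_i}W^{I^-\setminus J_i^-}\leq\ell\sigma r^{H-1}(8^{1-H}-1)\quad(i=1,2).
\]
Suppose that these bounds and $D_I$ hold. Lemma~\ref{lem:calm} with $\rho=\sigma(r/32)^H\geq8R$ gives $|x|\leq\sigma(r/32)^H$ on $[s+r/4,s+r]$. So $D_{J_i}$ holds for $i=1,2$, with $h+W^{I^-\setminus J_i^-}$ in place of $h$. These two events are independent, whence
\[
\mathsf a(r)\leq\delta+\mathsf a(r/8)^2 .
\]
For large $\sigma$ we have $\delta\leq1/4$, and induction gives $\mathsf a(r)\leq2\delta$ for all $r$.

\emph{Step 2: many scales.} Let $J$ be the set of integers $j$ with $\rho^{1/H}\leq4^j\leq T/3$. It has $n\geq\log_4(T\rho^{-1/H})-2$ elements. For $j\in J$ and $r=4^j$ put $I_j=[2r,3r]$. Suppose that $S(\rho,T)$ holds and $\xi_j\leq\ell\sigma$. Lemma~\ref{lem:calm} on $[0,2r]$ gives $|x_{2r}|\leq\sigma(r/4)^H$. So $D_{I_j}$ holds, with $h=W^{(-\infty,r)}$.

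On $S(\rho,T)$, therefore, either at least $n/2$ of the $\xi_j$ exceed $\ell\sigma$, or at least $n/2$ of the events $D_{I_j}$ occur. These events are independent, since the intervals $I_j^-$ are disjoint. By Lemma~\ref{lem:count} and Step 1,
\[
\PP\big(S(\rho,T)\big)\leq(Ce^{-c\sigma^2})^n+2^n(2\delta)^{n/2}.
\]
This gives the claim, because $\sigma^2=(c_0\kappa)^{2H}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tight}]
Let $X$ be the solution with $X_0=0$. It is enough to prove the tail bounds for $X_t$, uniformly in $t$. They show that the equation is not null. By Theorem~\ref{th:alternative} it is then ergodic, and the bounds pass to $\pi$. By (S3), Lemma~\ref{lem:calm} applies to $X$.

(1) For $y\geq8R$ let $\rho_j=2^jy$ and $\tau_j=\rho_{j+1}^{1-\beta}/(c_0\kappa)$. Fix $T$ and put $s_j=\sup_{t\leq T}\PP(|X_t|>\rho_j)$. Lemma~\ref{lem:calm} on $[(t-\tau_j)_+,t]$ gives
\[
s_j\leq s_{j+1}+\PP\big(\osc_{[0,\tau_j]}W>a\rho_j\big)\leq s_{j+1}+C\exp(-c\rho_j^q),
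\]
since $\rho_j^2\tau_j^{-2H}=c\rho_j^q$. As $s_j\to0$ and $q>0$, summation gives $s_0\leq Ce^{-cy^q}$, with constants independent of $T$.

(2) Here $u$ is bounded. Fix $1<\vartheta'<\vartheta$ and $t\geq 0$, and let $s$ be the last time before $t$ at which $|X_s|\leq R_*$. Suppose that $t-s\in(n,n+1]$. Then
\[
|X_{t-n}|\leq R_*+\|u\|_\infty+\osc_{[t-n-1,t-n]}W,
\]
and $|X|\geq R_*$ on $[t-n,t]$. The oscillation exceeds $\log n$ with probability at most $Ce^{-c\log^2n}$. By Lemma~\ref{lem:survive} and stationarity of the increments of $W$, for integers $N\to\infty$,
\[
\PP(t-s>N)\leq C\sum_{n\geq N}\Big(\big(n(C+\log n)^{-1/H}\big)^{-\vartheta'}+e^{-c\log^2n}\Big)=N^{1-\vartheta'+o(1)} .
\]
If $t-s\leq N$ and $y$ is large, Lemma~\ref{lem:calm} gives $|X_t|\leq y$ unless $\osc_{[t-N,t]}W>ay/2$. Take $N=\lfloor(y/\log y)^{1/H}\rfloor$. The last event then has probability at most $Ce^{-c\log^2y}$. Finally let $\vartheta'\uparrow\vartheta$.
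\end{proof}

\section{Non-Existence and Lower Tail Bounds}\label{sec:escape}

The main result of this section needs a condition on one component of the drift in one half-space.

\begin{thm}\label{th:escape}
Let Assumption~\ref{ass:main} hold, with $u$ bounded and $\supp g\subset\{|x|<R\}$. Suppose that for some $\kappa>0$
\begin{equation}\label{eq:half}
u^1(x)\geq-\kappa\,(x^1)^{\beta_c}\qquad\text{whenever }x^1\geq R.
\end{equation}
If \eqref{eq:sde} is ergodic then
\[
\pi(x^1>y)\geq y^{-(\theta(\kappa)-1)/H-o(1)}\qquad\text{as }y\to\infty.
\]
In particular, if $\kappa<\kappa_c$ then \eqref{eq:sde} is null.
\end{thm}

Until the end of its proof we assume that the equation is ergodic. We fix $\eps>0$ and use the notation of Proposition~\ref{prop:factor}. For each $n$ we shift the origin of time so that the stationary solution $X$ is defined on $[-K^n,\infty)$. Let
\[
\cG_j=\cF_{-K^j}\vee\cB([K^j,\infty)).
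\]
The increments of $B$ on $[-K^j,K^j]$ are independent of $\cG_j$, and $F_{j,n}\in\cG_j$. The first lemma shows that keeping $X$ near the origin costs only a factor of $2$ per annulus.

\begin{lem}\label{lem:descent}
There are $M,k\geq1$ such that for all $n>k$
\[
\PP\big(F_{k,n}\cap\{|X_{-K^k}|\leq M\}\big)\geq\tfrac12(\fp/2)^{n-k}.
\]
\end{lem}
\begin{proof}
Let $\delta>0$, to be chosen below, and take $M\geq1$ with $\pi(|x|>M)\leq\delta$. Put $s_j=-K^{j+1}$, $t_j=K^{j+1}-K^j$ and
\[
\mathsf e_j(m)=\sup_{|x|\leq M}\bP_{x+m}(|X_{t_j}|>M).
\]
This is a lower semicontinuous function of $m|_{[0,t_j]}$. By \eqref{eq:trap} there is $k\geq1$ such that $\E\,\mathsf e_j(m^{s_j})\leq2\delta$ for all $j\geq k-1$.

\emph{Step 1: removing the remote past.} On $[0,t_j]$ we have $m^{s_j}=m'+m''$, where $m'$ is $\cB(\sA_{j+1})$-measurable and
\[
m''=V^{j+2}_{s_j+\cdot}-V^{j+2}_{s_j}
\]
is independent of $\cB(\sA_{j+1})$. Call a path $h$ on $[0,t_j]$ \emph{admissible} if $h_0=0$, $|\dot h|\leq Lt_j^{H-1}$ and $|\ddot h|\leq Lt_j^{H-2}$. By Proposition~\ref{prop:factor}(a), $m''$ is admissible on $F_{j+2,n}$ for every $n\geq j+2$. Taking $n=j+2$ shows that $m''$ is admissible with probability at least $1/2$.

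By Lemma~\ref{lem:CMnorm} and scaling, the difference of two admissible paths equals $\sI f$ on $[0,t_j]$, with $\|f\|_{L^2}\leq CL$. So (S2) gives
\[
\mathsf e_j(m'+h)^2\leq C_1\,\mathsf e_j(m'+h')\qquad\text{for all admissible }h,h'.
\]
The constant $C_1$ does not depend on $j$, $M$ or $\delta$. Put $h'=m''$ and integrate over the event that $m''$ is admissible. This gives, for all admissible $h$,
\[
\mathsf e_j(m'+h)^2\leq2C_1\hat{\mathsf e}_j,\qquad\hat{\mathsf e}_j:=\E\big[\mathsf e_j(m^{s_j})\,\big|\,\cB(\sA_{j+1})\big].
\]
Let $E_{j+1}=\{\hat{\mathsf e}_j\leq\sqrt\delta\}\in\cB(\sA_{j+1})$. Then $\PP(E_{j+1}^c)\leq2\sqrt\delta$ for $j\geq k-1$. By (S1),
\begin{equation}\label{eq:return}
\PP\big(|X_{-K^j}|>M\,\big|\,\cG_{j+1}\big)\leq(2C_1\sqrt\delta)^{1/2}\quad\text{on }F_{j+2,n}\cap E_{j+1}\cap\{|X_{-K^{j+1}}|\leq M\}.
\end{equation}
We now fix $\delta$ so that $(2C_1\sqrt\delta)^{1/2}+2\sqrt\delta+\delta\leq\fp/4$.

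\emph{Step 2: descent through the scales.} For $k\leq j<n$ define
\[
D_j=O_n\cap\bigcap_{i=j}^{n-1}\big(F_i\cap E_i\cap\{|X_{-K^i}|\leq M\}\big)\in\cG_j .
\]
By stationarity, $\PP(D_{n-1})\geq\fp/2-2\sqrt\delta-\delta\geq\fp/4$. For $k\leq j\leq n-2$, the event $F_j\cap E_j$ is independent of $\cG_{j+1}$, and \eqref{eq:return} applies on $D_{j+1}$. Hence
\[
\PP(D_j\,|\,\cG_{j+1})\geq\fp-2\sqrt\delta-(2C_1\sqrt\delta)^{1/2}\geq\fp/2\qquad\text{on }D_{j+1}.
\]
Iterating gives $\PP(D_k)\geq\frac12(\fp/2)^{n-k}$.
\end{proof}

The second lemma moves $X$ out of the well, at a cost which does not depend on $n$. Put $r=K^k$ and $T=K^{n-1}$.

\begin{lem}\label{lem:launch}
There is $c>0$, independent of $n>k$, such that on $F_{k,n}\cap\{|X_{-r}|\leq M\}$
\[
\PP\big(X^1_t\geq\lambda t^H\text{ for all }t\in[0,T]\,\big|\,\cG_k\big)\geq c .
\]
\end{lem}
\begin{proof}
We work conditionally on $\cG_k$. Let $\QQ$ be the measure in \eqref{eq:CM} for $f=Ne_1\ind_{[-r,r]}$, with $N$ to be chosen. Let $U$ be the process $W^{(-r,r)}$ built on $B-\int f$. For $t\geq0$,
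\[
W_t-W_{-r}=V^k_t-V^k_{-r}+U_t-U_{-r}+N\chi(t)e_1,\qquad\chi(t)=c_H\int_{-r}^{t\wedge r}(t-v)^{H-1/2}\dd v .
\]
The function $\chi$ is continuous and strictly positive on $[0,\infty)$. By (S2), (S4), boundedness of $u$ and \eqref{eq:block0}, there is a constant $C$, independent of $N$ and $n$, such that with $\QQ$-probability at least $1/2$
\[
\Big|\int_{-r}^0b(X_s)\dd s\Big|\leq C,\qquad|U_t-U_{-r}|\leq C+\tfrac12\lambda t^H\quad\text{for all }t\geq0.
\]
On this event, Proposition~\ref{prop:factor} gives, for $0\leq t\leq T$,
\begin{align*}
X^1_0+W^1_t&=X^1_{-r}+\int_{-r}^0b^1(X_s)\dd s+W^1_t-W^1_{-r}\\
&\geq\phi_t+\kappa\int_0^t\phi^{\beta_c}+\tfrac12\lambda t^H+N\chi(t)-C_2,
\end{align*}
where $C_2=M+2C+2Lr^H$. Choose $N$ such that $\frac12\lambda t^H+N\chi(t)\geq C_2+R+1$ for all $t\geq0$. By (S3), \eqref{eq:half} and Lemma~\ref{lem:compare} we obtain $X^1_t\geq\phi_t\geq\lambda t^H$ on $[0,T]$. Now \eqref{eq:CM} with $p=2$ gives the claim, with $c=\frac14e^{-2rN^2}$.
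\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:escape}]
For $s\geq0$ consider the event
\[
\mathcal E_s=\big\{|X_{s-r}|\leq M,\ X^1_{s+t}\geq\lambda t^H\text{ for all }t\in[0,T]\big\}.
\]
By the two lemmas and stationarity, $\PP(\mathcal E_s)\geq cT^{-\theta(\kappa)-\eps}$, with $c$ independent of $n$. Fix $\Delta>r$ with $\lambda(\Delta-r)^H>M$. The events $\mathcal E_s$ with $s\in\Delta\mathbb N\cap[0,T/2]$ are pairwise disjoint, since $\mathcal E_s$ forces $X^1_{s'-r}>M$ for every later $s'$ in this set. Each of them implies $X^1_T\geq\lambda(T/2)^H$. Therefore
\[
\pi\big(x^1\geq\lambda(T/2)^H\big)\geq c\,T^{1-\theta(\kappa)-\eps}.
\]
The values $T=K^{n-1}$ form a geometric sequence and $\eps$ is arbitrary, so the tail bound follows. If $\kappa<\kappa_c$ then $\theta(\kappa)<1$, and the right side is unbounded for small $\eps$. So the equation cannot be ergodic, and by Theorem~\ref{th:alternative} it is null.
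\end{proof}

Above the threshold a single Cameron--Martin shift gives the right order of the tail.

\begin{prop}\label{prop:lower}
In the setting of Theorem~\ref{th:tight}(1), $\pi(|x|>y)\geq e^{-Cy^q}$ for large $y$.
\end{prop}
\begin{proof}
Let $X$ be stationary and $T=y^{1-\beta}$. We choose $f\geq0$ supported in $[0,T]$, with $\|f\|^2_{L^2}\leq CN^2y^q$. We then work under the measure $\QQ$ associated with $fe_1$, for which $W=W'+e_1\sI f$ with $W'$ an fBm. By (S2) and (S4), the constants $C$ in the events below do not depend on $N$ or $y$.

Suppose that $\beta\leq0$, so that $u$ is bounded. Put $\gamma=1/(1-\beta)>H$ and $f(v)=N(1+v)^{\gamma-H-1/2}$. Then $(\sI f)_t\geq cNt^\gamma$ on $[1,T]$. With $\QQ$-probability at least $1/2$,
\[
|X_0|+\Big|\int_0^1b(X_s)\dd s\Big|\leq C,\qquad|W'_t|\leq Ct^\gamma\quad\text{for all }t\geq1.
\]
On this event $X^1_1+W^1_t-W^1_1\geq(cN-C)t^\gamma$ on $[1,T]$. We have $\gamma\beta+1=\gamma$, and $u^1(x)\geq-\Lambda\kappa(x^1)^\beta$ for $x^1\geq R$. So for large $N$, Lemma~\ref{lem:compare} applies on $[1,T]$ with $\phi_t=t^\gamma$, and gives $X^1_T>T^\gamma=y$. Conclude by \eqref{eq:CM}.

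Suppose that $0<\beta<1$, so that $T\leq y$. Take $f=NyT^{-H-1/2}$, for which $(\sI f)_T=cNy$. With $\QQ$-probability at least $1/2$ we have $|X_0|+|W'_T|+|\int_0^Tg(X_s)\dd s|\leq Cy$. Since $|u(x)|\leq C(1+|x|^\beta)$ and $Ty^\beta=y$, on this event
\[
cNy\leq Cy+|X_T|+C\int_0^T|X_t|^\beta\ind_{\{|X_t|>y\}}\dd t .
\]
For large $N$, either $|X_T|>y$ or the integral exceeds $y$. By \eqref{eq:CM} and Markov's inequality,
\[
\tfrac14e^{-N^2y^q}\leq\pi(|x|>y)+\frac Ty\int_{|x|>y}|x|^\beta\,\pi(\dd x)\leq C\,\pi(|x|>y)^{1/2}.
\]
The last step uses Cauchy--Schwarz and the upper bound of Theorem~\ref{th:tight}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For $\kappa'<\kappa$ close to $\kappa$, Assumption~\ref{ass:confine} holds with $\kappa'$ in place of $\kappa$, $\Lambda=2$ and $R$ large. So (1) follows from Theorem~\ref{th:tight}(1) and Proposition~\ref{prop:lower}. If $\beta<\beta_c$ or $u=0$, then \eqref{eq:half} holds with any positive constant once $R$ is large, and Theorem~\ref{th:escape} gives (2). If $\beta=\beta_c$, then \eqref{eq:half} holds with any constant $\kappa''>\kappa$. Claims (3) and (4) follow from Theorems~\ref{th:tight}(2) and~\ref{th:escape} on letting $\kappa'\uparrow\kappa$ and $\kappa''\downarrow\kappa$, because $\theta$ is continuous.
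\end{proof}

\appendix
\section{Stability Estimates for the Singular Drift}\label{app:stability}

We prove Proposition~\ref{prop:stability}. For $H\geq1/2$ it is Gr\"onwall's lemma, so let $H<1/2$. Put $\tau=1+\alpha H$ and $\tau'=1+(\alpha-1)H$, and note that $\tau>\tau'>1/2$. Let $\|\cdot\|_\alpha$ be the norm of $B^\alpha_{\infty,\infty}$. For an adapted process $\varphi$ on $[s,t]$ define
\[
\|\xi\|_{p,p';r}=\big\|\E[|\xi|^p|\cF_r]^{1/p}\big\|_{L^{p'}},\qquad
\llbracket\varphi\rrbracket_{\eta,p,p'}=\sup_{s\leq r<r'\leq t}\frac{\|\varphi_{r'}-\E[\varphi_{r'}|\cF_r]\|_{p,p';r}}{(r'-r)^\eta}.
\]
This seminorm does not change when a deterministic path is added to $\varphi$, which is why all constants are uniform in $\psi$.

We use two consequences of the stochastic sewing lemma \cite{Le20}, in the form given in \cite[Props.~3.3 and~3.4]{DHL25}. For $f\in C^\infty_b$, adapted $\varphi,\varphi'$, $2\leq p<\infty$ and $\Delta=t-s\leq1$,
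\begin{equation}\label{eq:A1}
\Big\|\int_s^tf(\varphi_r+\tilde W_r)\dd r\Big\|_{p,\infty;s}\leq C\|f\|_\alpha\,\Delta^\tau\big(1+\llbracket\varphi\rrbracket_{\tau,p,\infty}\Delta^{\tau'}\big),
\end{equation}
\begin{multline}\label{eq:A2}
\Big\|\int_s^t\big(f(\varphi_r+\tilde W_r)-f(\varphi'_r+\tilde W_r)\big)\dd r\Big\|_{L^p}\\
\leq C\|f\|_\alpha\,\Delta^{\tau'}\Big(\llbracket\varphi-\varphi'\rrbracket_{1/2,p,p}\,\Delta^{1/2}+\big(1+\llbracket\varphi\rrbracket_{\tau,p,\infty}\big)\sup_{r\in[s,t]}\|\varphi_r-\varphi'_r\|_{L^p}\Big).
\end{multline}

Let $X=X^{\psi,n}$ and $\varphi=X-\tilde W$. The seminorm $\llbracket\varphi\rrbracket_{\tau,p,\infty}$ is finite, because $g^n+u$ is Lipschitz: compare $X$ after time $r$ with the solution driven by $\E[\tilde W|\cF_r]$. We bound it uniformly by applying \eqref{eq:A1} to the integral of $g^n$, and using
\[
\big\|u(X_{r'})-u(\E[X_{r'}|\cF_r])\big\|_{p,\infty;r}\leq C(r'-r)^H+C\llbracket\varphi\rrbracket_{\tau,p,\infty}(r'-r)^\tau
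\]
for the integral of $u$. This gives $\llbracket\varphi\rrbracket_{\tau,p,\infty}\leq C+C\Delta^{\tau'}\llbracket\varphi\rrbracket_{\tau,p,\infty}$. Hence $\llbracket\varphi\rrbracket_{\tau,p,\infty}\leq C$ on intervals shorter than some $\Delta_0$, where $C$ and $\Delta_0$ do not depend on $n$, $\psi$ or $s$. On such intervals, part (2) is \eqref{eq:A1} for $\varphi+z$ and \eqref{eq:A2} for the pair $\varphi$, $\varphi+z$. Summation extends it to intervals of length at most one.

For part (1), let $X'=X^{\psi',n'}$, $D=(X-\psi)-(X'-\psi')$ and
\[
\delta=\|\psi-\psi'\|_{C([0,T])}+\|g^n-g^{n'}\|_\alpha .
\]
Let $[D]$ be the $\frac12$-H\"older seminorm of $D$ on $[s,t]$, as a path in $L^p$. Apply \eqref{eq:A2} to $g^n$, \eqref{eq:A1} to $g^n-g^{n'}$, and the Lipschitz bound to $u$. For $\Delta\leq\Delta_0$ this gives
\[
\|D_t-D_s\|_{L^p}\leq C\Delta^{\tau'}\big([D]\,\Delta^{1/2}+\|D_s\|_{L^p}+\delta\big).
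\]
The same holds on every subinterval. Since $\tau'>1/2$, the term containing $[D]$ can be absorbed on intervals of a fixed small length. As $D_0=0$, iteration gives $\|D_t-D_s\|_{L^p}\leq C_T\,\delta\,|t-s|^{1/2}$ on $[0,T]$. Kolmogorov's criterion with $p=4$ gives $\|\sup_{[0,T]}|D|\|_{L^2}\leq C_T\delta$, which proves (1).\qed

\end{document}
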